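# Every motive occurs in a Feynman period

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimal motives of the convergent massless Feynman integrals $\int\Omega/\Psi_\Gamma^{D/2}$, with $D$ even, generate the whole category of mixed motives over $\mathbb Q$. In particular, Brown's cosmic Galois group is the full motivic Galois group. Moreover, every simple motive occurs, up to a Tate twist, in the minimal motive of a single such integral. The results are unconditional.

## 1. Introduction

Let $\Gamma$ be a connected graph with $N\ge2$ edges and $\ell$ loops. Multiple edges and two-valent vertices are allowed. Let $\Psi_\Gamma=\sum_T\prod_{e\notin T}\alpha_e$, summed over spanning trees. If $D=2N/\ell$ is an even integer and the projective integral
$$P_\Gamma=\int_{\alpha>0}\frac{\Omega}{\Psi_\Gamma^{D/2}},\qquad \Omega=\sum_e\pm\,\alpha_e\,d\alpha_1\cdots\widehat{d\alpha_e}\cdots d\alpha_N,$$
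converges, we call it a *Feynman period*. Every convergent integral $\int Q\,\Omega/\Psi_\Gamma^d$ with $Q\in\mathbb Q[\alpha]$ is a rational linear combination of these (Lemma 4.1).

Since the computations of Broadhurst and Kreimer [BK], a central question has been which motives Feynman integrals belong to. Bloch, Esnault and Kreimer [BEK] and Brown [B1] write $P_\Gamma$ canonically as the pairing of a form $\omega$ with a cycle $\sigma$ in a motive $\mathrm{mot}_\Gamma$. Nasrollahpoursamami [N] gives a toric construction of such motives for amplitudes, through GKZ systems.

These motives can be much larger than the integral requires. The intrinsic object is the *minimal motive* $M_\Gamma$ [B2]. It is the smallest subobject of $\mathrm{mot}_\Gamma$ containing $\omega$, divided by its largest subobject killed by $\sigma$. Its simple constituents occur in every motive that has the motivic lift of $P_\Gamma$ as a motivic period.

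### Previous results

* Belkale and Brosnan [BB] proved that graph hypersurfaces generate a localization of the Grothendieck ring of varieties. This involves neither $\omega$ nor $\sigma$, so it gives no lower bound on $M_\Gamma$.
* Brown and Schnetz [BS] found an eight-loop graph whose point counts involve a K3 surface. Brown and Doryn [BDo] proved that its Feynman form is not of Tate type in the cohomology of the hypersurface complement. This concerns one motive and does not involve $\sigma$.
* Explicit evaluations, for example [PS, Po], produce periods of mixed Tate motives over number fields.
* In the opposite direction, Brown [B1] proved that the motivic Feynman periods of bounded weight span a finite-dimensional space. So Feynman periods are strongly constrained at all loop orders.

### The result

Let $\mathcal T$ be either of the following Tannakian categories:

* Nori's mixed motives over $\mathbb Q$ [HM];
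* the category generated by their Betti–de Rham realizations, which is the setting of [B1, B2].

**Theorem.**

**(a)** *For every simple object $V$ of $\mathcal T$ there are a Feynman period $P_\Gamma$ and an integer $j$ such that $V(-j)$ is a subquotient of $M_\Gamma$.*

**(b)** *The objects $M_\Gamma$ generate $\mathcal T$ under direct sums, tensor products, duals and subquotients.*

*Both statements hold using only graphs whose vertices have valence at most three.*

Brown's *cosmic Galois group* $C_{0,0}$ is the quotient of the motivic Galois group that acts faithfully on the motivic periods of graphs without masses or momenta. By (b), **the cosmic Galois group is the whole motivic Galois group**. It also follows that every Kontsevich–Zagier period is a polynomial over $\mathbb Q$ in the entries of the period matrices of the $M_\Gamma$ and their inverse determinants.

By (a), every elliptic curve over $\mathbb Q$, every newform and every irreducible Artin motive is needed, up to twist, for some motivic Feynman period. Under Grothendieck's period conjecture, the same is true for the real numbers $P_\Gamma$.

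The dimension $D$ depends on the motive, and the case of fixed $D=4$ is not settled here. The theorem also does not say that every period is a linear combination of the numbers $P_\Gamma$.

### Method

We use the cohomology of the graph hypersurface complement twisted by $x^\varepsilon$, with formal exponents $\varepsilon$. The proof has three steps.

1. The Galois conjugates of the cycle $\sigma$ detect every non-torsion twisted class (§3). The Hodge filtration reduces this to injectivity of the Mellin transform.
2. Up to a factor of rank one, the Taylor coefficients in $\varepsilon$ are combinations of Feynman periods of larger graphs (§4). They are built by the star–triangle transformation.
3. The twisted cohomology of graphs contains the cohomology of every variety (§§5–6).

Formal twisted cohomology as a home for $\varepsilon$-expansions comes from Brown–Dupont [BDu] and the work announced in [Du]. Injectivity of the Mellin transform was used to count master integrals in [BBKP]. Relation (3.4) below is from [N, §5]; see also [NP]. The encoding in §5 is in the tradition of von Staudt, Mnëv and [BB].

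## 2. Twisted cohomology

### 2.1. Conventions

Varieties are quasi-projective over $\mathbb Q$. Let $G$ be the group of complex points of the Betti Tannaka group of $\mathcal T$, and let $\tau:G\to\mathbb C^\times$ be the character of $\mathbb Q(1)$. Cohomology has complex coefficients and is viewed as a representation of $G$. "Mixed Tate" means that all simple constituents are of the form $\mathbb Q(j)$.

We use the six operations on Nori motivic sheaves and their compatibility with the Betti and Hodge realizations [IM, Te, Tu]. All maps between cohomology groups below come from these operations, so they are $G$-equivariant. Exactness can be checked on the underlying sheaves.

We identify a motivic period $[M,\sigma,\omega]$ with the matrix coefficient $h\mapsto\sigma(h\omega)$ on $G$. Its value at $h=1$ is the integral.

### 2.2. The logarithm sheaf

For the torus $\mathbb G_m^r$ put $R=\mathbb C[[\varepsilon_1,\dots,\varepsilon_r]]$, with maximal ideal $\mathfrak m$ and fraction field $K$. Let $G$ act by $h\varepsilon_i=\tau(h)\varepsilon_i$.

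Let $\mathrm{Log}_k$ be the $k$-th symmetric power of the Kummer extension $0\to\mathbb Q(1)^r\to\mathrm{Log}_1\to\mathbb Q\to0$. The limit $\mathrm{Log}=\varprojlim\mathrm{Log}_k$ is the usual logarithm sheaf. Its complex realization is the rank-one local system of $R$-modules defined by
$$\nabla=d+\sum_i\varepsilon_i\,d\log x_i ,$$
and $\mathrm{Log}_k=\mathrm{Log}/\mathfrak m^{k+1}$. The Hodge bundle $F^p$ is spanned by the monomials in $\varepsilon$ of degree at most $-p$.

For a tuple of units $f:X\to\mathbb G_m^r$ put $\mathcal L=f^*\mathrm{Log}$. Then $H^i(X,\mathcal L)=\varprojlim H^i(X,\mathcal L_k)$ is a finitely generated $R$-module with a semilinear action of $G$. If $f'$ consists of monomials in $f$, there is a linear substitution $R\to R'$ with $\mathcal L'=\mathcal L\otimes_RR'$.

A smooth affine $X$ of dimension $n$ has the homotopy type of an $n$-dimensional complex. So $H^n(X,\mathcal L)$ commutes with any change of coefficient ring. In particular $H^n(X,\mathcal L)/\mathfrak m^{k+1}=H^n(X,\mathcal L_k)$.

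We use the Gabber–Loeser vanishing theorem ([GL, Thm. 3.4.1], [LMW, Thm. 3.2]):

> For a perverse sheaf $\mathcal P$ on $\mathbb G_m^r$, one has $H^i(\mathbb G_m^r,\mathcal P\otimes\mathrm{Log})=0$ for $i\neq0$. Hence $H^0(\mathbb G_m^r,-\otimes\mathrm{Log})$ is exact on perverse sheaves.

A *pair* $(X,f)$ is a smooth irreducible affine variety $X$, of dimension $n$ say, with a quasi-finite map $f$ to a split torus. Then $Rf_*$ is perverse t-exact, so $H^i(X,\mathcal L)=0$ for $i\ne n$. Put
$$\mathcal M(X,f)=H^n(X,\mathcal L)\otimes_RK .$$
This space has dimension $|\chi(X)|$.

### 2.3. Two kinds of operators

We treat (a) and (b) together, by following an operator $u$ that acts naturally on all representations of $G$.

* **Type I:** $u$ is an element of $G$ with $\tau(u)=1$.
* **Type II:** fix a Levi subgroup of $G$ and a simple object $V$ that is not Tate. Then $u$ is the projector onto the Levi-isotypic components that occur in some $V(j)\otimes\mathbb C$. It kills an object $M$ exactly when no twist of $V$ is a subquotient of $M$.

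In both cases $u$ commutes with equivariant maps and with Tate twists. So it acts $R$-linearly on twisted cohomology. If $M'$ is mixed Tate, then $u$ acts on $M\otimes M'$ as $u\otimes u$ in type I, and as $u\otimes1$ in type II.

Fix $u$. Call a pair **good** if $u$ acts on $\mathcal M(X,f)$ by a scalar in $K$.

**Lemma 2.1.** *Let $(X,f)$ be a pair.*

1. *If $(X,f)$ is good, and $f'$ is quasi-finite and consists of monomials in $f$, then $(X,f')$ is good.*
2. *If $(X',f)$ is good for a dense affine open $X'\subset X$, then $(X,f)$ is good.*
3. *Let $g_1,\dots,g_s$ be nonzero functions whose reduced common zero locus $Y$ is smooth and irreducible. If $(X[1/g_1\cdots g_s],f)$ is good, then $(Y,f)$ is good.*
4. *Let $W=\{p\in\mathbb G_m^I:\sum p_i=-1\}$. If $(X\times W,(f,p))$ is good, then $(X,f)$ is good.*

*Proof.* (1) Let $E=H^n(X,\mathcal L)$ and $\mathfrak p=\ker(R\to R')$. Both $E\otimes K$ and $E\otimes K'=\mathcal M(X,f')$ have dimension $|\chi(X)|$. Hence $E_{\mathfrak p}$ is free. So $u$ is a scalar on $E_{\mathfrak p}$, and therefore on $E\otimes K'$.

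(2) The map $\mathbb Q_X[n]\to Rj_*\mathbb Q_{X'}[n]$ is injective as a map of perverse sheaves. So $\mathcal M(X,f)\to\mathcal M(X',f)$ is injective.

(3) Put $X_A=X[1/\prod_{i\in A}g_i]$, and consider the Čech spectral sequence
$$E_1^{a,b}=\bigoplus_{|A|=a}H^b(X_A,\mathcal L)\ \Rightarrow\ H_Y^{a+b}(X,\mathcal L).$$
It is concentrated in the row $b=n$. By the Gysin isomorphism, a Tate twist of $\mathcal M(Y,f)$ is therefore a subquotient of $\bigoplus_A\mathcal M(X_A,f)$. By the proof of (2), $u$ acts on all these summands by the same scalar.

(4) The variety $W$ is the complement of $|I|+1$ general hyperplanes in $\mathbb P^{|I|-1}$. So $\mathcal M(W,p)$ is a line, and each $H^*(W,\mathcal L_k)$ is mixed Tate. By the Künneth formula, $u$ acts on the product as $u\otimes\lambda$ for a nonzero scalar $\lambda$. ∎

## 3. The positive orthant detects every class

### 3.1. Motivic Mellin transforms

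Let $X$ be smooth of dimension $n$ and $\sigma$ an oriented connected component of $X(\mathbb R)$. Let $f$ be a tuple of units positive on $\sigma$, and $\omega$ a regular $n$-form.

A *model* is an open embedding $j:X\to U$ such that:

* $U$ is smooth and $B=U\setminus X$ is a simple normal crossings divisor;
* $\sigma$ is relatively compact in $U(\mathbb C)$;
* $\omega$ is regular on $U$.

The residues of $\nabla$ modulo $\mathfrak m^{k+1}$ are nilpotent. So the analytic complex $\Omega_U^\bullet(\log B)(-B)\otimes R/\mathfrak m^{k+1}$ resolves $j_!\mathcal L_k$. Its last term is $\Omega^n_U\otimes R/\mathfrak m^{k+1}$, so $\omega$ defines a class $[\omega]\in H^n(U,j_!\mathcal L)$.

Trivializing $\mathcal L$ on $\sigma$ by the positive branch of $f^\varepsilon$ gives
$$\textstyle\int_\sigma:H^n(U,j_!\mathcal L)\to H^n_c(\sigma,\mathcal L)\to R .$$
For $h\in G$ define
$$J_h(\omega;f)=h^{-1}\Big(\int_\sigma h[\omega]\Big)\in R .$$
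Then $J_1(\omega;f)$ is the Taylor series of $\int_\sigma f^\varepsilon\omega$. As a function of $h$, the coefficient of $\varepsilon^a$ is a matrix coefficient of $H^n(U,j_!\mathcal L_{|a|})(-|a|)$.

Any two models are dominated by a third, namely a log resolution of the closure of $X$ in their product. Pull-back preserves $[\omega]$ and $\int_\sigma$. So **$J$ is independent of the model**, and hence invariant under isomorphisms of $(X,\sigma)$. It is also linear in $\omega$, multiplicative for products, and compatible with monomial substitutions in $f$.

Call $X$ *positive* if $X=T\setminus\{P=0\}$, where $T$ is a split torus with coordinates $x$, and $P=\sum P_bx^b$ has positive coefficients. We then take $\sigma=\{x>0\}$, and call $\omega$ *convergent* if it is absolutely integrable on $\sigma$.

**Lemma 3.1.** *Let $X$ be positive.*

1. *There is a toric model that works for all convergent forms. Replacing $P$ by $PP'$, where $P'$ has positive coefficients, does not change $J$.*
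2. *If the $x_i$ are monomials in $f$, then $J_h$ is induced by a $K$-linear form on $\mathcal M(X,f)$, and*
$$J_h(h'v)=h'\big(J_{hh'}(v)\big).\tag{3.1}$$

*Proof.* (1) Take a smooth projective fan refining the normal fan of the Newton polytope of $P$. Let $U$ be the complement of the closure of $\{P=0\}$ in its toric variety. In each affine chart, $P$ is a monomial times a polynomial with positive coefficients and nonzero constant term. So $U$ contains the compact closure of $\sigma$.

This closure meets each toric divisor in a set with nonempty interior in its real points. So a convergent form has no pole along that divisor. For the second assertion, use one fan for both polynomials and restrict from one model to the other.

(2) Around each component of $B$, the monodromy of $\mathcal L$ is $e^{2\pi i l(\varepsilon)}$ for a nonzero linear form $l$. Hence $j_!\mathcal L\to Rj_*\mathcal L$ becomes an isomorphism after tensoring with $K$. Formula (3.1) follows from the definition. ∎

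We will remove hypersurfaces with positive equations freely, using (1).

**The simplex.** Let $\Delta$ be a product of varieties $\{p_0+\dots+p_m=1,\ p_i\ne0\}$. It is positive, and affine space is a model for every polynomial form $\xi$. Hence all coefficients of $J_h(\xi;p)$ are matrix coefficients of mixed Tate motives. The untwisted relative cohomology is $\mathbb Q(0)$, so the constant term is the number $\int\xi$, for every $h$.

Put $\beta_h=J_h(dp;p)\in R^\times$. Since $|\chi(\Delta)|=1$, the space $\mathcal M(\Delta,p)$ is a line. Therefore
$$J_h(\xi;p)=r_\xi\,\beta_h,\qquad \beta_{hu}=\lambda_u\,\beta_h\quad(u\text{ of type I}),\tag{3.2}$$
with $r_\xi$ and $\lambda_u$ independent of $h$. Setting $h=1$ shows that $\lambda_u\in R^\times$, and that $r_\xi\in R^\times$ if $\int\xi\ne0$.

Next we lift the formula $\log\varphi=\int_1^\varphi dt/t$.

**Lemma 3.2.** *Let $X$ be positive and $\omega$ convergent. Suppose that $\varphi$ and $\varphi-1$ are units on $X$, positive on $\sigma$. Put*
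$$X'=\{(x,t):t\ne0,1,\varphi(x)\},\qquad\sigma'=\{x\in\sigma,\ 1<t<\varphi(x)\}.$$
*If $\eta$ denotes the exponent of $\varphi$, then*
$$[\eta^1]\,J_h(\omega;f,\varphi)=J_h(\omega\wedge dt/t;f),\tag{3.3}$$
*where the right side is taken on $(X',\sigma')$.*

*Proof.* We may assume that $f$ contains the coordinates $x_i$, since their exponents can be set to zero afterwards.

Let $U$ be a toric model. The function $1/\varphi$ is bounded on $\sigma$, so it is regular on $U$. Let $\pi:U'\to U$ be a log resolution of
$$\{ab=1/\varphi\}\subset U\times\mathbb A^2,\qquad t=1/a,$$
with boundary the complement of $X'$, chosen so that $\pi^{-1}X=X\times\mathbb G_m$. On $\sigma'$ we have $0<a,b<1$, so $\sigma'$ is relatively compact. Locally $\omega$ is a logarithmic form times an equation of $B$, so $\omega\wedge dt/t$ is regular on $U'$. Thus $j':X'\to U'$ is a model.

Let $\mathcal K$ be the local system on $X$ with fibres $H^1(\mathbb G_m,\{1,\varphi(x)\})$. It is $\varphi^*\mathrm{Log}_1(-1)$. The left side of (3.3) is computed in $H^n(U,j_!(\mathcal L\otimes\mathcal K))$, from the class $\omega\otimes[dt/t]$ and the cycle $\sigma\otimes[1,\varphi]$.

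Over $X$ we have $R\pi_*j'_!\mathcal L=\mathcal L\otimes\mathcal K[-1]$. Adjunction therefore gives
$$\rho:H^n(U,j_!(\mathcal L\otimes\mathcal K))\to H^{n+1}(U',j'_!\mathcal L).$$
This map respects integration, by Fubini's theorem for smooth forms vanishing near $B$.

The source and target of $\rho$ both map to
$$H^n(X,\mathcal L\otimes\mathcal K)=H^{n+1}\big(X\times\mathbb G_m,\{t=1\}\cup\{t=\varphi\};\mathcal L\big).$$
Both maps are isomorphisms over $K$, because some monomial in $x$ vanishes on each component of $B$ and of $\pi^{-1}B$. The two classes have the same image $\omega\wedge dt/t$. So they correspond under $\rho$ up to torsion, and every $J_h$ kills torsion. ∎

### 3.2. Detection

Let $X$ be positive, take $f=x$, and assume that the Newton polytope of $P$ has full dimension. Write $[a,d]$ for the class of $x^aP^{-d}\,d\log x$, where $d\ge1$ and $d\log x=\bigwedge_i d\log x_i$.

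For any affine function $\langle w,\cdot\rangle-w_0$, integration by parts along $\sum w_ix_i\partial_i$ gives
$$\big(\langle w,a+\varepsilon\rangle-dw_0\big)[a,d]=d\sum_bP_b\big(\langle w,b\rangle-w_0\big)[a+b,d+1].\tag{3.4}$$

The form $[a,d]$ is convergent exactly when $\langle w,a\rangle-dw_0>0$ for each facet inequality $\langle w,\cdot\rangle\geq w_0$ of the polytope. A general form is convergent exactly when each monomial of its numerator is. Both facts follow by reading off pole orders on a toric model.

**Proposition 3.3.** *The convergent forms span $\mathcal M(X,x)$. If $v\in\mathcal M(X,x)$ satisfies $J_h(v)=0$ for all $h\in G$, then $v=0$.*

*Proof.* Put $E=H^n(X,\mathcal L)$. Call a class in $E$ *algebraic* if it is a $\mathbb C[\varepsilon]$-linear combination of regular forms.

*Step 1. For each algebraic $v$ there is a nonzero polynomial $c(\varepsilon)$ such that $c(\varepsilon)v$ is the class of one convergent form, independent of $\varepsilon$.*

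Apply (3.4) to an integral facet inequality. In each nonzero term on the right, the quantity $\langle w,a\rangle-dw_0$ has increased by at least one for that facet. It has not decreased for any other facet. Iterating, we write $c(\varepsilon)v$ as a polynomial combination of convergent forms. Finally,
$$\varepsilon_i[\phi\,d\log x]=-[(x_i\partial_i\phi)\,d\log x],$$
and $x_i\partial_i$ preserves convergence. This proves Step 1.

Regular forms span $E/\mathfrak mE=H^n(X)$, so they generate $E$ by Nakayama's lemma. The first assertion follows.

*Step 2. An algebraic $v$ with $J_1(v)=0$ is torsion.*

Write $c(\varepsilon)v=[\phi\,d\log x]$ as in Step 1. The Mellin transform $\int_\sigma x^\varepsilon\phi\,d\log x$ is holomorphic on a tube around $(i\mathbb R)^n$, and its Taylor series at $0$ vanishes. By Fourier inversion, $\phi=0$.

*Step 3. For each integer $p$, every element of $\varprojlim_kF^pH^n(X,\mathcal L_k)$ is algebraic.*

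Let $\bar X$ be a compactification with normal crossings boundary $\partial$. We use the logarithmic description of the Hodge filtration for an admissible unipotent variation [Sa, §3]. It says that $F^pH^n(X,\mathcal L_k)$ is the image of the $n$-th hypercohomology of the complex with terms
$$\Omega^i_{\bar X}(\log\partial)\otimes\mathbb C[\varepsilon]_{\deg\le i-p}\pmod{\mathfrak m^{k+1}} .$$
For $k\ge n-p$ this complex does not depend on $k$. Its hypercohomology is finite-dimensional, so it surjects onto the limit. Restriction to the affine variety $X$ shows that its image consists of algebraic classes.

*Step 4.* Let $E_0=\{v\in E:J_h(v)=0\text{ for all }h\}$. It is an $R$-submodule, so it is $\mathfrak m$-adically closed. By (3.1) it is stable under $G$.

Deligne's splitting $\bigoplus I^{p,q}$ is functorial and compatible with tensor products. So it defines a cocharacter $\mathbb C^\times\to G$, acting by $z^p$ on $I^{p,q}\subset F^p$. Decompose $v\in E_0$ as a convergent sum $\sum_pv^p$ of eigenvectors for this cocharacter. Each $v^p$ lies in $E_0$, because $E_0$ is stable and closed.

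By Step 3, $v^p$ is algebraic. By Step 2, it is torsion. The torsion submodule is closed, so $v$ is torsion. ∎

## 4. Logarithms from graphs

Use the conductances $x_e=1/\alpha_e$ and the polynomial $\Phi_\Gamma=\sum_T\prod_{e\in T}x_e$, which is the determinant of the reduced Laplacian. Put
$$T_\Gamma=\mathbb G_m^{E(\Gamma)}/\mathbb G_m,\qquad X_\Gamma=T_\Gamma\setminus\{\Phi_\Gamma=0\}.$$
This is a positive variety. The exponents $\varepsilon_e$ satisfy $\sum\varepsilon_e=0$, and forms are written in homogeneous coordinates.

The blow-up that defines $\mathrm{mot}_\Gamma$ in [BEK, B1] gives a model in the sense of §3.1. So the motivic Feynman period is the function $h\mapsto J_h(\Omega/\Psi_\Gamma^{D/2})$, with $f$ empty. Let $\mathcal F$ be the $\mathbb C$-span of these functions for graphs of valence at most three.

**Lemma 4.1.** *For every convergent form $\omega$ on any $X_\Gamma$, the function $h\mapsto J_h(\omega)$ lies in $\mathcal F$.*

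*Proof.* Let $\omega=Q\,\Omega/\Psi_\Gamma^d\neq0$. Convergence forces the Newton polytope to have full dimension, so $\Gamma$ is 2-connected.

Split a vertex of valence at least four into two vertices of smaller valence, joined by a new edge $e$. This edge is not a bridge. So the new graph has polynomial $\Psi'=\alpha_eA+\Psi_\Gamma$ with $A\ne0$. Under the substitution $\alpha_e=s\Psi_\Gamma/A$, the form $d\cdot QA\,\Omega/\Psi'^{\,d+1}$ becomes the product of $\omega$ and $d\cdot(1+s)^{-d-1}ds$. The latter is a polynomial form on a 1-simplex, with integral $1$. So we may assume that all valences are at most three.

We may also assume that $Q=\prod\alpha_e^{\nu_e-1}$, where $\nu_e\ge1$ by convergence. Subdivide each edge $e$ into $\nu_e$ edges, whose variables sum to $\alpha_e$. The form $\Omega/\Psi^d$ of the subdivided graph is the product of $\omega$ and the volume form of a product of simplices. ∎

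We will use the star–mesh formula, which is a Schur complement of the Laplacian. Suppose that a vertex is joined to distinct neighbours $i$ with conductances $c_i$, and let $s=\sum c_i$. Deleting the vertex and adding conductance $c_ic_j/s$ between each pair of neighbours divides $\Phi$ by $s$.

Now choose $k$ triangles in a 2-connected graph $\Gamma$, with repetitions allowed. In the $i$-th triangle choose two edges $e_i,e_i'$. Let $F\mapsto\overline F$ denote the substitution
$$\varepsilon=\sum_i\eta_i(\mathbf 1_{e_i}-\mathbf 1_{e_i'}),\qquad R\to\Lambda=\mathbb C[\eta_1,\dots,\eta_k]/(\eta_1^2,\dots,\eta_k^2).$$

**Proposition 4.2.** *There are units $b_h\in\Lambda$, for $h\in G$, with the following properties.*

1. *For every convergent $\omega$, the coefficients of $h\mapsto b_h\,\overline{J_h(\omega;x)}$ lie in $\mathcal F$.*
2. *The coefficients of $h\mapsto b_h^{-1}$ are matrix coefficients of mixed Tate motives.*
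3. *For $u$ of type I, the ratio $b_{hu}/b_h$ does not depend on $h$.*

*Proof. Step 1: raising exponents.* A convergent monomial form $[a,d]$ has all $a_e\ge1$. Relation (3.4) gives
$$(a_e+\varepsilon_e)[a,d]=d\sum_{T\ni e}[a+\mathbf 1_T,d+1].$$
The factor on the left is a unit of $R$, and the forms on the right are convergent. So it suffices to treat $\omega=[a,d]$ with $d\ge3$ and all $a_e>k$.

*Step 2: separating the triangles.* Form $\Gamma'$ by adding, for each $i$, new edges parallel to the three edges of the $i$-th triangle. Give them conductances $y_{i1},y_{i2},y_{i3}$, the first two being parallel to $e_i$ and $e_i'$. Let $m_e\leq k$ be the number of new copies of $e$, and give the original edge the conductance $z_e$.

Then $\Phi_{\Gamma'}=\Phi_\Gamma(x)$, where $x_e$ is the sum of $z_e$ and the conductances of its copies. Put
$$\omega'=\prod_ez_e^{a_e-m_e-1}\,\frac{dz\,dy}{\Phi_{\Gamma'}^d}.$$
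Dividing each conductance by the corresponding total $x_e$ identifies $X_{\Gamma'}\setminus\{\prod x_e=0\}$ with $X_\Gamma\times\Delta$. Here $\Delta$ is a product of simplices that does not depend on $\omega$. The form $\omega'$ becomes the product of $\omega$ and a positive polynomial form $\xi$.

Give the unit $y_{i1}/y_{i2}$ the exponent $\eta_i$. By multiplicativity and (3.2),
$$J_h\big(\omega';(y_{i1}/y_{i2})_i\big)=r\,b_h\,\overline{J_h(\omega;x)}\quad\text{in }\Lambda ,$$
where $b_h$ and the unit $r$ are the images of $\beta_h$ and $r_\xi$. Properties (2) and (3) follow from those of $\beta_h$. It remains to show that the coefficients of the left side lie in $\mathcal F$.

*Step 3: trading a logarithm for a vertex.* Consider one new triangle and drop the index $i$. Put $q(y_1,y_2,y_3)=y_1y_2+y_2y_3+y_3y_1$. Then
$$\frac{y_1}{y_2}=\frac{\varphi_1}{\varphi_2},\qquad\varphi_1=\frac q{y_2y_3},\quad\varphi_2=\frac q{y_1y_3}.$$
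So each coefficient in $\Lambda$ is a signed sum of motivic integrals of $\omega'$, with at most one factor $\log\varphi_1$ or $\log\varphi_2$ for each new triangle. By symmetry it is enough to show how to remove a factor $\log\varphi_1$.

Both $\varphi_1$ and $\varphi_1-1=y_1(y_2+y_3)/(y_2y_3)$ have positive coefficients. So Lemma 3.2 applies after removing their zeros. Substitute
$$t=\frac{q(y',y_2,y_3)}{y_2y_3},\qquad y_1=y'+y''.$$
The new variety is again positive, and its cycle is given by $y',y''>0$. The edge $y_1$ has become two parallel edges, and $dy_1dy_2dy_3$ has been replaced by
$$\frac{y_2+y_3}{q(y',y_2,y_3)}\,dy'\,dy_2\,dy_3\,dy''.$$

Now replace the triangle $(y',y_2,y_3)$ by a star:
$$y'=\frac{c_2c_3}s,\qquad y_2=\frac{c_1c_3}s,\qquad y_3=\frac{c_1c_2}s,\qquad s=c_1+c_2+c_3.$$
This is an isomorphism from $\{s\ne0\}\subset\mathbb G_m^3$ to $\{q\neq0\}\subset\mathbb G_m^3$, with inverse $c=(q/y',q/y_2,q/y_3)$. It preserves the positive orthants. We have
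$$q=\frac{c_1c_2c_3}{s},\qquad dy'dy_2dy_3=\frac{c_1c_2c_3}{s^3}\,dc_1dc_2dc_3 .$$
The new graph $\Gamma''$ has $\Phi_{\Gamma''}=s\,\Phi_{\Gamma'}$. Hence
$$\frac{y_2+y_3}{q}\,\frac{dy'dy_2dy_3}{\Phi_{\Gamma'}^d}=c_1(c_2+c_3)\,s^{d-3}\,\frac{dc_1dc_2dc_3}{\Phi_{\Gamma''}^d}.$$

Since $d\ge3$, the numerator is a polynomial. We have obtained a convergent form on $X_{\Gamma''}$, with one logarithm fewer. The other new triangles are untouched, so we can repeat the operation. When no logarithms remain, Lemma 4.1 applies. ∎

Call a connected graph *triangle-connected* if any two of its edges are linked by a chain of triangles in which consecutive triangles share an edge. Then the vectors $\mathbf 1_e-\mathbf 1_{e'}$, for $e,e'$ in a common triangle, span the space of exponents. Each of these vectors is a difference of two spanning trees, so the Newton polytope of $\Phi_\Gamma$ has full dimension.

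The coefficient of $\eta_1\cdots\eta_k$ in $\overline F$ is the derivative of $F$ at $0$ in the $k$ chosen directions. So for such a graph, $F=0$ as soon as $\overline F=0$ for all choices of triangles and edges.

**Corollary 4.3.** *Suppose that on all $M_\Gamma$ with valences at most three, $u$ acts as the identity (type I) or as zero (type II). Then $(X_\Gamma,x)$ is good for every triangle-connected $\Gamma$.*

*Proof. Type I.* The functions in $\mathcal F$ are invariant under $h\mapsto hu$. By (3.1) and Proposition 4.2,
$$\overline{J_h(u\omega)}=(b_h/b_{hu})\,\overline{J_h(\omega)},$$
and the factor depends on neither $h$ nor $\omega$. Fix a positive convergent form $\omega_0$. The identity
$$J_h(u\omega)\,J_1(\omega_0)=J_h(\omega)\,J_1(u\omega_0)$$
then holds after every substitution, so it holds in $R$. With $\lambda=J_1(u\omega_0)/J_1(\omega_0)$ we get $J_h(u\omega-\lambda\omega)=0$ for all $h$. Proposition 3.3 shows that $u=\lambda$.

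*Type II.* Let $u$ act on regular functions on $G$ through the right regular representation. Its kernel contains $\mathcal F$ and is stable under multiplication by mixed Tate matrix coefficients. By Proposition 4.2, the kernel contains every Taylor coefficient of $h\mapsto J_h(\omega;x)$.

By (3.1), passing from a class to such a coefficient is equivariant up to a Tate twist. So $J_h(u\omega)=0$ for all $h$, and Proposition 3.3 gives $u=0$. ∎

## 5. From graphs to arbitrary subvarieties of a torus

In this section $Y\subset\mathbb G_m^m$ is closed, smooth and irreducible, and no coordinate is identically $1$ on $Y$.

**Lemma 5.1.** *There are $r\ge m$ and finitely many equations of the form*
$$\sum_{k\in A}z_k+\sum_{k\in A'}z_k^2=1,\qquad A\cap A'=\emptyset,\tag{5.1}$$
*whose reduced solution set $Y'\subset\mathbb G_m^r$ projects isomorphically onto a dense open subset of $Y$.*

*Proof.* Start with $z_1,\dots,z_m$. A *step* adjoins a variable equal to $1-\sum_Az_k-\sum_{A'}z_k^2$, provided that this polynomial in $z_1,\dots,z_m$ is not identically zero on $Y$. Call a polynomial *reachable* if it is the value of a variable after finitely many steps.

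The constant $1$ is reachable. A reachable polynomial can be placed in arbitrarily many variables, by repeating a step or by using $z_i=1-(1-z_i)$. If $a$ is reachable, so are $-a=1-1-a$ and $-a^2$. It follows that a sum of reachable polynomials is reachable whenever it is nonzero on $Y$.

Given reachable $a$ and $b$, choose the sign so that $a\pm b$ is nonzero on $Y$. Then $\pm2ab=(a\pm b)^2-a^2-b^2$ is reachable. So every nonzero integer multiple of a monomial becomes reachable after multiplication by a large power of $2$.

We can therefore write the equations of $Y$ as $a_1+\dots+a_s=0$ with reachable $a_i$. Impose them as $1+a_1+\dots+a_s=1$, on distinct variables. The solution set is the graph of the adjoined polynomials over the open subset of $Y$ where none of them vanishes. ∎

**Proposition 5.2.** *There is a triangle-connected graph $\Gamma$ such that, if $(X_\Gamma,x)$ is good, then $(Y,z)$ is good.*

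*Proof.* **The graph.** Its vertices are *centres* $0,1,\dots,r$ and a set $I$ of *terminals*. Each terminal has a *support* contained in $\{1,\dots,r\}$. The terminals are:

* one terminal $o$ with full support;
* for each $k\ge1$, terminals $t_k,t_k',t_k'',v_k$ with support $\{k\}$;
* for each equation (5.1), a terminal $w$ with support $A\cup A'$;
* one or two terminals with empty support, so that $|I|$ is even. Call one of them $*$.

Join every two terminals, with conductances $x_{ij}$. Join each terminal $i$ to the centre $0$ and to the centres in its support, with conductances $x_{ki}$. This graph is triangle-connected.

Put $x_{ki}=0$ for missing edges, normalize $x_{0*}=1$, and set
$$s_k=\sum_ix_{ki},\qquad g_{ij}=\sum_{k=0}^r\frac{x_{ki}x_{kj}}{s_k}.$$

**Step 1: a rank stratum of the Laplacian.** Let $T^\circ\subset T_\Gamma$ be the open set where all $s_k\ne0$. Let $L$ be the reduced Laplacian of the complete graph on $I$ with conductances $x_{ij}+g_{ij}$. On $T^\circ$, the star–mesh formula gives $\Phi_\Gamma=\det L\cdot\prod_ks_k$.

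Let $\mu=|I|-1$. The map $L:T^\circ\to\mathrm{Sym}_\mu$ to symmetric matrices is smooth, as one sees by varying the $x_{ij}$. Put
$$Z=L^{-1}(0)=\{x_{ij}=-g_{ij}\text{ for all }i\neq j\}.$$

The variety $Z$ is closed in $T_\Gamma$. Indeed, writing $t=t_k$ and $t'=t_k'$, it satisfies
$$s_0\,x_{*j}=-x_{0*}x_{0j},\qquad s_k\Big(x_{tt'}+\frac{x_{0t}x_{0t'}}{s_0}\Big)=-x_{kt}x_{kt'}.\tag{5.2}$$
So neither $s_0$ nor any $s_k$ can vanish on its closure.

Let $\mathrm{Sym}_\mu^\circ$ be the set of invertible symmetric matrices, of dimension $\kappa=\mu(\mu+1)/2$. It retracts onto the compact $\kappa$-manifold $U(\mu)/O(\mu)$. This manifold is orientable because $\mu$ is odd, so $H^\kappa(\mathrm{Sym}_\mu^\circ)$ has rank one. Gaussian elimination stratifies $\mathrm{Sym}^\circ_\mu$ by products of split tori and affine spaces. Hence $H^\kappa(\mathrm{Sym}_\mu^\circ)$ is a Tate motive.

Let $j:X_\Gamma\to T_\Gamma$ and $\iota:Z\to T_\Gamma$ be the inclusions, and let $n=\dim T_\Gamma$. Since $\mathrm{Sym}_\mu^\circ$ is a cone, smooth base change gives
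$$\iota^*Rj_*\mathbb Q=R\Gamma(\mathrm{Sym}_\mu^\circ)\otimes\mathbb Q_Z .$$
Every perverse sheaf $\mathcal P$ surjects onto $\iota_*\,{}^p\!H^0\iota^*\mathcal P$. Thus $Rj_*\mathbb Q[n]$ surjects onto a Tate twist of $\iota_*\mathbb Q_Z[n-\kappa]$. By exactness, a twist of $\mathcal M(Z,x)$ is a quotient of $\mathcal M(X_\Gamma,x)$. So $(Z,x)$ is good.

**Step 2: coordinates.** Let $Z^+$ be the open set $\{\prod s_k\ne0\}$ in the torus with coordinates $x_{ki}$. Then $Z=Z^+[1/\prod g_{ij}]$.

The tuple $f^+=((x_{ki}),-s_0)$ is an immersion of $Z^+$ into a torus. On $Z$ it consists of monomials in $x$, by (5.2). By Lemma 2.1(1), $(Z,f^+)$ is good.

For terminals $i$, and for $k\ge1$ in the support of $i$, define
$$p_i=-\frac{x_{0i}}{s_0},\qquad z_{ki}=\frac{x_{ki}\,x_{0t_k}}{x_{kt_k}\,x_{0i}},\qquad\rho_k=-\frac{x_{kt_k}^2\,s_0}{x_{0t_k}^2\,s_k}.$$
Put $z_{ki}=0$ outside the support. Then $z_{kt_k}=1$, and $p$ lies in the variety $W$ of Lemma 2.1(4).

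These functions identify $Z^+$ with the open subset of $W\times(\text{torus})$ where all the sums $\sum_iz_{ki}p_i$ are nonzero. The inverse is
$$x_{0i}=\frac{p_i}{p_*},\qquad x_{ki}=\rho_k\,z_{ki}\,x_{0i}\sum_jz_{kj}\,p_j .$$
In these coordinates,
$$g_{ij}=\frac{x_{0i}x_{0j}}{s_0}\Big(1-\sum_{k\ge1}\rho_kz_{ki}z_{kj}\Big).$$

**Step 3: imposing the equations.** Write $z_k=z_{ko}$. Impose $g_{ij}=0$ for the pairs in the following table. Each row uses the rows above it.

| Pairs $\{i,j\}$ | Effect |
|---|---|
| the three pairs among $t_k,t_k',t_k''$ | $\rho_k=z_{kt_k'}=z_{kt_k''}=1$ |
| $\{v_k,o\}$ | $z_{kv_k}=1/z_k$ |
| $\{w,t_k\}$ for $k\in A$ | $z_{kw}=1$ |
| $\{w,v_k\}$ for $k\in A'$ | $z_{kw}=z_k$ |
| $\{w,o\}$ | equation (5.1) |

The reduced zero locus $Z'\subset Z^+$ is therefore an open subset of $Y'\times W$. It is nonempty, because $p_*$ occurs in none of the sums $\sum_iz_{ki}p_i$. So $Z'$ is smooth and irreducible, and it is a dense affine open subset of $Y\times W$.

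By Lemma 2.1(2) and (3), the pair $(Z',f^+)$ is good. The functions $z_1,\dots,z_m$ and $p_i$ are monomials in $f^+$, and they define an immersion of $Z'$. Parts (1), (2) and (4) of Lemma 2.1, in that order, show that $(Y,z)$ is good. ∎

## 6. Proof of the theorem

It remains to remove the twist and to pass to arbitrary motives.

**Proposition 6.1.** *Suppose that $(X_\Gamma,x)$ is good for all triangle-connected $\Gamma$. Then $u$ acts on every object of $\mathcal T$ by the scalar by which it acts on $\mathbb Q(0)$.*

*Proof.* **Step 1: smooth affine varieties.** Let $X\subset\mathbb A^{m-1}$ be closed, smooth and irreducible, of dimension $\delta$. Then $\delta<m$. After multiplying by $\mathbb A^1$ we may assume $\delta\ge1$.

Let $l:\mathbb A^{m-1}\to\mathbb A^m$ be a general affine map defined over $\mathbb Q$, and put
$$Y=\{(x,z)\in X\times\mathbb G_m^m:z=l(x)\}\ \cong\ l(X)\cap\mathbb G_m^m .$$
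By Proposition 5.2, $(Y,z)$ is good.

The variety $Y$ is a general linear section of dimension $\delta$ of $X\times\mathbb G_m^m$. We use the Lefschetz theorem for smooth quasi-projective varieties [GM, Part II, §1.2]. For any local system, the restriction
$$H^i(X\times\mathbb G_m^m)\to H^i(Y)\tag{6.1}$$
is bijective for $i<\delta$ and injective for $i=\delta$.

We claim that $E=H^\delta(Y,\mathcal L)$ is torsion-free. Let $0\ne a\in\mathfrak m$. The group $H^i(\mathbb G_m^m,\mathrm{Log}/a)$ is the Koszul cohomology of $R/a$ for the generators $e^{2\pi\sqrt{-1}\,\varepsilon_k}-1$ of $\mathfrak m$. It vanishes for $i<\operatorname{depth}R/a=m-1$.

Since $\delta-1<m-1$, the Künneth formula and (6.1) give $H^{\delta-1}(Y,\mathcal L/a)=0$. So multiplication by $a$ is injective on $E$, as claimed.

Thus $u$ acts on $E$ by a scalar. This scalar lies in $R$, because $R$ is normal. Hence $u$ is a scalar on $E/\mathfrak mE=H^\delta(Y)$. By (6.1), this space contains
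$$\bigoplus_{i=0}^{\delta}H^i(X)\otimes H^{\delta-i}(\mathbb G_m^m).$$
Each second factor is a nonzero sum of Tate motives. So $u$ acts on all $H^i(X)$ by one scalar. That scalar is its value on $\mathbb Q(0)\subset H^0(X)$.

**Step 2: all motives.** By Jouanolou's trick, Step 1 extends to all smooth quasi-projective varieties.

Every Nori motive is a subquotient of a sum of twists of motives $H^i(U,B)$, where $U$ is smooth and $B=B_1\cup\dots\cup B_s$ has simple normal crossings. This follows from generation by very good pairs [HM, Ch. 9] and resolution of singularities.

Let $g_k$ be the canonical section of $\mathcal O(B_k)$. In the total space of $\bigoplus_k(\mathcal O(B_k)\oplus\mathcal O)$, consider
$$\pi:\widetilde U=\{a_kb_k=g_k\text{ for all }k\}\to U .$$
The variety $\widetilde U$ is smooth. Over a small polydisc centred at a point lying on exactly $c$ of the $B_k$, it has the homotopy type of $(S^1)^{s-c}$. So the top cohomology sheaf of $R\pi_*\mathbb Q$ is $R^s\pi_*\mathbb Q=j_!\mathbb Q(-s)$, where $j:U\setminus B\to U$.

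Over $U\setminus B$, the coordinates $b_k$ make $\pi$ a trivial bundle with fibre $\mathbb G_m^s$. Its top class gives, by adjunction, a map $j_!\mathbb Q(-s)[-s]\to R\pi_*\mathbb Q$. This map splits the projection onto the top cohomology sheaf. Therefore $H^i(U,B)(-s)$ embeds in $H^{i+s}(\widetilde U)$, and the result follows. ∎

**Proof of (a).** Two parallel edges give $M_\Gamma=\mathbb Q(0)$, which settles the case where $V$ is Tate.

Otherwise, suppose that no twist of $V$ occurs in any $M_\Gamma$ with valences at most three. The type II operator $u$ of $V$ then kills all these objects, and it kills $\mathbb Q(0)$. By Corollary 4.3 and Proposition 6.1, it kills every object of $\mathcal T$. But it is the identity on $V$, a contradiction. ∎

**Proof of (b).** Let $G_0\subset G$ be the kernel of the action on the $M_\Gamma$ with valences at most three. By Tannaka duality we must show that $G_0=1$.

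Corollary 4.3 and Proposition 6.1, applied to operators of type I, give $G_0\cap\ker\tau=1$. The commutator $[G,G_0]$ lies in this intersection, so $G_0$ is central.

An element $h\in G_0$ therefore acts as a $G$-endomorphism of $H^1(\mathbb G_m,\{1,2\})$. This is a non-split extension of $\mathbb Q(-1)$ by $\mathbb Q(0)$, because $\log2\notin2\pi i\,\mathbb Q$. So the two eigenvalues $1$ and $\tau(h)^{-1}$ must agree. Thus $\tau(h)=1$, and $h=1$. ∎
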